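\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\did}{\mathbf{d}}
\newcommand{\die}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\co}{\mathbf{Comp}}
\newcommand{\LV}{\mathbf{\Lambda}}
\newcommand{\hp}{\mathrm{hom}_\Pi}
\newcommand{\ex}{\mathrm{ext}^1_\Pi}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
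\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Typ}{\mathrm{Typ}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Poles of intertwining operators and multiples of irreducible components of Lusztig's characteristic variety in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the pole of the standard intertwining operator for an arbitrary pair of irreducible representations of inner forms of $p$-adic general linear groups. It is the generic dimension of a Hom-space over the preprojective algebra, as predicted by Droschl, once one of the two multisegments is multiplied by an explicit integer $k$ and the dimension is divided by $k$. This proves Droschl's conjecture whenever one of the two components commutes strongly with itself, and for all large multiples of any pair. We deduce that the component of a $\square$-irreducible representation is rigid, which was the open half of a conjecture of Geiss--Schr\"oer and Lapid--M\'inguez.
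\end{abstract}

\section{Introduction}
Multisegments parametrize both the irreducible representations of $p$-adic general linear groups and the irreducible components of Lusztig's characteristic varieties in type $A$. A series of conjectures predicts that parabolic induction can be read off from general points of these components, \emph{cf.} \cite{GS}, \cite{LM25}, \cite{Dro25}. Most of what is known requires one of the components to contain an open orbit. In this paper we compute the poles of intertwining operators with no hypothesis on either component.

We first fix notation. Let $\mathbf F$ be a non-archimedean local field, $\mathbf D$ a central division algebra over $\mathbf F$, and $\rho$ a cuspidal representation of a general linear group over $\mathbf D$. Let $\nu_\rho$ be the positive power of $\lvert-\rvert$ for which $\rho\times\rho\nu_\rho$ is reducible. A multisegment $\fm$ is a finite sum of intervals $[a,b]\subset\ZZ$. The Zelevinsky classification attaches to it an irreducible representation $\Z(\fm)$ with cuspidal support in $\{\rho\nu_\rho^i:i\in\ZZ\}$, see \cite{Zel}, \cite{LM16}. We write $\Lambda(\pi,\sigma)$ for the order of the pole at $s=0$ of the standard intertwining operator
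\[M_{\pi,\sigma}(s)\colon\sigma\lvert-\rvert^s\times\pi\lvert-\rvert^{-s}\to\pi\lvert-\rvert^{-s}\times\sigma\lvert-\rvert^s.\]
Pole orders add up over cuspidal lines, so nothing is lost by fixing $\rho$.

A module over the preprojective algebra $\Pi$ is a triple $x=(V,e,f)$, where $V$ is a finite-dimensional $\ZZ$-graded complex vector space and $e,f$ are commuting endomorphisms of degrees $1$ and $-1$. The modules with dimension vector $\did$ form the variety $\LV(\did)$, on which $G_\did=\prod_i\mathrm{GL}(V_i)$ acts. The orbits $O_\fm$ in the space $E^+(\did)$ of all $e$ are indexed by multisegments. The closures $C(\fm)$ of $\{(e,f)\in\LV(\did):e\in O_\fm\}$ make up the set $\co(\did)$ of irreducible components. A component is \emph{rigid} if it contains an open orbit. We denote by $\hp(C,D)$ and $\ex(C,D)$ the minimal dimensions of $\Hom_\Pi$ and $\mathrm{Ext}^1_\Pi$ on $C\times D$, and by $(-,-)$ the Cartan form of type $A_\infty$. If $\pi,\sigma$ correspond to $C\in\co(\did)$, $D\in\co(\die)$, then the invariant $\fd$ of \cite{Dro25} and Crawley-Boevey's identity read
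\begin{equation}\label{E:CB}
\begin{aligned}
\fd(\pi,\sigma)&=\Lambda(\pi,\sigma)+\Lambda(\sigma,\pi)-(\did,\die),\\
\ex(C,D)&=\hp(C,D)+\hp(D,C)-(\did,\die).
\end{aligned}
\end{equation}
We are concerned with the following two conjectures.

\begin{conjecture}[\cite{Dro25}]\label{C:pole}
For all multisegments $\fm,\fn$,
\[\Lambda(\Z(\fm),\Z(\fn))=\hp(C(\fn),C(\fm)),\qquad\fd(\Z(\fm),\Z(\fn))=\ex(C(\fn),C(\fm)).\]
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture 5.3]{GS}, \cite[Conjecture 3.4.C]{LM25}}]\label{C:rigid}
The component $C(\fm)$ is rigid if and only if $\Z(\fm)$ is $\square$-irreducible, that is, $\Z(\fm)\times\Z(\fm)$ is irreducible.
\end{conjecture}

Droschl proved Conjecture~\ref{C:pole} when one of the multisegments is balanced \cite{Dro25}, and recently when one of the components is rigid \cite{Dro26b}. For arbitrary pairs he showed that $\Lambda$ lies between $\hp-\ex$ and $\hp$ \cite{Dro26a}. The last two papers treat $\mathbf D=\mathbf F$. For related formulas for reachable simple modules in monoidal categorifications, see \cite{CCJ}, \cite{CFM}. As for Conjecture~\ref{C:rigid}, rigidity implies $\square$-irreducibility by \cite[Theorem 1]{Dro26b}. Lapid and M\'inguez proved the converse for multisegments without repeated segments \cite{LM26}.

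Our main theorem gives the exact order for every pair.

\begin{theorem}\label{T:main}
Let $\fm$ and $\fn$ be multisegments consisting of $r\ge1$ and $r'\ge1$ segments. For every $k\ge rr'$,
\[\Lambda(\Z(\fm),\Z(\fn))=\tfrac1k\hp(C(k\fn),C(\fm))=\tfrac1k\hp(C(\fn),C(k\fm)),\]
\[\fd(\Z(\fm),\Z(\fn))=\tfrac1k\ex(C(k\fn),C(\fm)).\]
\end{theorem}

\begin{corollary}\label{C:main}
Keep the notation of Theorem~\ref{T:main}.
\begin{enumerate}
\item $\Lambda(\Z(k\fm),\Z(k'\fn))=kk'\Lambda(\Z(\fm),\Z(\fn))$ for all $k,k'\ge1$.
\item Conjecture~\ref{C:pole} holds for $(k\fm,k'\fn)$ as soon as $\max(k,k')\ge rr'$.
\item Conjecture~\ref{C:pole} holds for $(\fm,\fn)$ if one of the two components commutes strongly with itself, that is, if $\ex(C(\fm),C(\fm))=0$ or $\ex(C(\fn),C(\fn))=0$.
\end{enumerate}
\end{corollary}

Part (3) contains the balanced and the rigid case. It also applies, for every $\fn$, to non-rigid examples such as Leclerc's $\fm=[4,5]+[2,4]+[3,3]+[1,2]$. We do not prove Conjecture~\ref{C:pole} for all pairs. By Theorem~\ref{T:main} it is equivalent to the identity $\hp(C(k\fn),C(\fm))=k\,\hp(C(\fn),C(\fm))$, a question of linear algebra which we leave open. Conjecture~\ref{C:rigid} does follow in full, from \cite[Theorem 1]{Dro26b} and our second theorem.

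\begin{theorem}\label{T:rigid}
If $\Z(\fm)$ is $\square$-irreducible, then $C(\fm)$ is rigid.
\end{theorem}

The proof compares $\Lambda$ with the maximum of a linear form on the flags of a general point of $C(\fm)$. This maximum is a tropical $F$-polynomial, and its relation to multiples (Proposition~\ref{P:stable}) is a version of results of Crawley-Boevey \cite{CB} and Fei \cite{Fei}. There are three further steps.

First, the pole is visible on an extreme matrix coefficient of the operator (Proposition~\ref{P:corner}). Such coefficients are familiar for $R$-matrices, \emph{cf.} \cite{FR}, \cite{HZ}. Second, every extremal flag type of $C(\fm)$ is seen by the Jacquet modules of $\Z(\fm)$, which gives the lower bound. This rests on an analogue of the valuative independence of theta functions \cite{CMMM}, which we prove by a Chern class argument modelled on Mukai's proof of the connectedness of moduli of sheaves, \emph{cf.} \cite[§4]{KLS}. Third, a congruence modulo an auxiliary prime $p$ gives $p^2\Lambda(\Z(\fm),\Z(\fn))\le\hp(C(p\fn),C(p\fm))$. This step was suggested by Lusztig's quantum Frobenius map and its categorification by Qi \cite{Qi}. Like \cite{Dro26b}, it uses vanishing cycles.

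\section{Homological algebra}\label{S:hom}
Fix a finite interval $I\subset\ZZ$ containing the supports of all modules and multisegments considered, and an integer $n\ge2\lvert I\rvert$.

\subsection{Flags}
We order the set $B=I\times\{1,\ldots,n\}$ of \emph{blocks} first by the second coordinate and then by the first. For $b=(i,l)$ put $i_b=i$. Define a bilinear form on $\ZZ^B$, with standard basis $(\epsilon_b)$, by
\[\langle\epsilon_b,\epsilon_{b'}\rangle=\begin{cases}(i_b,i_{b'})&b'<b,\\1&b'=b,\\0&b'>b,\end{cases}\]
where $(i,i')$ is the Cartan matrix. If $\lvert\alpha\rvert$ is the dimension vector $(\sum_l\alpha_{i,l})_i$, then
\begin{equation}\label{E:sym}
\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle=(\lvert\alpha\rvert,\lvert\beta\rvert).
\end{equation}

A \emph{flag} of $x=(V,e,f)$ is a chain of graded subspaces $0=F_0\subseteq\dots\subseteq F_n=V$ such that
\[eF_l\subseteq F_{l-1},\qquad fF_l\subseteq F_l.\]
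Its \emph{type} is $(\dim(F_l/F_{l-1})_i)_{(i,l)}\in\NN^B$. The flags of type $\alpha$ form a projective variety $\Fl_\alpha(x)$, with tautological bundles $\cU_{(i,l)}=(F_l/F_{l-1})_i$. Sums and intersections of flags are flags. The smallest flag is $(\im e^{n-l})_l$, and the largest is the \emph{kernel flag} $(\ker e^l)_l$. The type of either one determines the orbit of $e$. We write $\gamma(\fm)$ for the type of the kernel flag if $e\in O_\fm$. It is additive in $\fm$.

Having a flag of a given type is a closed condition on $x$. Hence $C=C(\fm)$ has a dense $G_\did$-stable subset $C^\circ$, open in $\LV(\did)$, on which $e\in O_\fm$ and on which the set of types of flags is constant. We call this set $\Typ(C)$.

Let $R=\C[t,e,f]$, bigraded by $\deg t=(0,1)$, $\deg e=(1,-1)$, $\deg f=(-1,0)$, and let $\cV=V[t,t^{-1}]$. Extending a flag by $0$ for $l<0$ and by $V$ for $l>n$, we obtain a bigraded $R$-submodule $\cF=\bigoplus_lF_lt^l$ of $\cV$, which is free over $\C[t]$. Let $\cA$ be the category of finite-dimensional bigraded $R$-modules supported on $I\times\{1,\ldots,n-1\}$. It is the module category of a finite-dimensional algebra. Flags contained in $F$ correspond to quotients of $\cF$ lying in $\cA$. Flags containing $F$ correspond to submodules of $\cV/\cF$ lying in $\cA$. If $F'$ is a flag of any module, then the image of a homomorphism $\cF'\to\cV/\cF$ lies in $\cA$.

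Let $S$ be a bigraded $R$-module with finite-dimensional homogeneous pieces. Write $\Hom^d$ for the space of $\C[t]$-linear maps $\cF\to S$ of bidegree $d$. We define the complex $K^\bullet(F,S)$, in degrees $0,1,2$, as
\[\Hom^{(0,0)}\xrightarrow{d^0}\Hom^{(1,-1)}\oplus\Hom^{(-1,0)}\xrightarrow{d^1}\Hom^{(0,-1)},\]
\[d^0\varphi=([e,\varphi],[f,\varphi]),\qquad d^1(u,v)=[e,v]-[f,u].\]
It is exact in $S$, and its terms depend only on the filtered space $(V,F)$ and on $S$. We denote its cocycles by $Z^j(F,S)$ and its cohomology by $H^j(F,S)$. If $F$ and $F'$ are flags of $x$ and $x'$, of types $\alpha$ and $\beta$, then $H^0(F,\cF')$ consists of the homomorphisms $x\to x'$ which respect the flags. Counting homogeneous basis vectors shows that the Euler characteristic of $K^\bullet(F,\cF')$ is $\langle\alpha,\beta\rangle$.

\begin{lemma}\label{L:dual}
We have $H^2(F,S)^*\cong\Hom_R(S,\cV/\cF)$.
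\end{lemma}
\begin{proof}
Pair $\C[t]$-linear maps $\varphi\colon\cF\to S$ and $\psi\colon S\to\cV/\cF$ whose bidegrees add up to $(0,-1)$ by $\operatorname{res}_{t=0}\operatorname{tr}(\psi\varphi)$. This pairing is perfect, as one sees by splitting $\cF$ into free $\C[t]$-modules of rank one. Up to signs, the transpose of $d^1$ is $\psi\mapsto([f,\psi],[e,\psi])$.
\end{proof}

\begin{lemma}\label{L:chern}
Let $x,y$ be $\Pi$-modules and let $\gamma$ be the type of the kernel flag of $y$. Consider the virtual bundle $\cK=\sum_b\langle\gamma,\epsilon_b\rangle\,\cU_b$ on $\Fl_\beta(x)$. If $c_j(-\cK)\neq0$ in $H^{2j}(\Fl_\beta(x),\C)$, then
\[\dim\Hom_\Pi(y,x)\ge\langle\gamma,\beta\rangle+j.\]
In particular, this holds with $j=0$ whenever $\Fl_\beta(x)\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $F'$ be the kernel flag of $y$. As $F$ runs through $\Fl_\beta(x)$, the $K^\bullet(F',\cF)$ form a complex of vector bundles of class $\cK$. Since $F'$ is the largest flag of $y$, Lemma~\ref{L:dual} gives $H^2(F',\cF)=0$. Thus $Z^1$ is a vector bundle and $\cK=K^0-Z^1$. Choose a linear projection from the space of all linear maps $y\to x$ onto $\Hom_\Pi(y,x)$. Together with $d^0$ it gives a map $K^0\to Z^1\oplus\Hom_\Pi(y,x)$ which is injective on every fibre. The cokernel is a vector bundle of rank $\dim\Hom_\Pi(y,x)-\langle\gamma,\beta\rangle$ with the Chern classes of $-\cK$.
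\end{proof}

\subsection{Multiples of a multisegment}
We set
\[h(\fm,\fn)=\max_{\beta\in\Typ(C(\fm))}\langle\gamma(\fn),\beta\rangle.\]
If $F$ has type $\beta$, a telescoping sum gives
\begin{equation}\label{E:tele}
\langle\gamma(\fn),\beta\rangle=\sum_{[a,b]\in\fn}\bigl(\dim(F_{b-a+1})_a-\dim(F_{b-a+1})_{a-1}\bigr).
\end{equation}
We need the following description of the non-commutative rank of a space of matrices.

\begin{thm}[\cite{FoRe}, \cite{IQS}, \cite{DM}]\label{T:nc}
Let $A,A'$ be finite-dimensional complex vector spaces and $\mathcal S\subseteq\Hom(A,A')$ a subspace. Put $c=\max_{U\subseteq A}(\dim U-\dim\mathcal S(U))$. For $k\ge\max(1,\dim A)$, a general element of $\mathcal S\otimes\mathrm{Mat}_k(\C)$ has a kernel of dimension $kc$.
\end{thm}

\begin{prop}\label{P:stable}
In the notation of Theorem~\ref{T:main}, $\hp(C(k\fn),C(\fm))=k\,h(\fm,\fn)$ for $k\ge rr'$.
\end{prop}
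\begin{proof}
The inequality $\ge$ follows from Lemma~\ref{L:chern}. For the converse fix $x=(V,e,f)\in C(\fm)^\circ$ and $(V_0,e_0)$ with $e_0\in O_\fn$. Let $A^j$ be the space of maps $\varphi\colon V_0\to V$ of degree $j$ with $\varphi e_0=e\varphi$. Then $\dim A^0\le rr'$. Let $\End^\bullet(e_0)$ be the graded centralizer of $e_0$, and put $\cE=\End^\bullet(e_0)[\zeta]$ with $\zeta$ central of degree $-1$. Then $A^\bullet$ is a right $\cE$-module, with $\varphi\zeta=f\varphi$. We apply Theorem~\ref{T:nc} to the maps $A^0\to A^{-1}$ given by $\cE^{-1}$.

We claim that $c\le h(\fm,\fn)$. For a subspace $U\subseteq A^0$ define a flag of $x$ by
\[F_l=\im e^{n-l}+\sum_{j\ge0,\ \varphi\in U}f^j\varphi(\ker e_0^l).\]
The first summand vanishes for $l\le\lvert I\rvert$. Evaluation on generators of the indecomposable summands of $(V_0,e_0)$ identifies $A^j$ with $\bigoplus_{[a,b]\in\fn}(\ker e^{b-a+1})_{a+j}$. Under this identification
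\[U\subseteq\bigoplus_{[a,b]\in\fn}(F_{b-a+1})_a,\qquad\bigoplus_{[a,b]\in\fn}(F_{b-a+1})_{a-1}\subseteq U\cE^{-1}.\]
For the second inclusion, let $w\in\ker e_0^{b-a+1}$ have degree $a-1+j$. Let $g\in\End^{j-1}(e_0)$ send the generator of the summand $[a,b]$ to $w$ and kill the other summands. Then the vector $f^j\varphi(w)$, placed in the summand $[a,b]$, corresponds to $\varphi g\zeta^j$. The claim now follows from \eqref{E:tele}.

Replacing $\fn$ by $k\fn$ replaces $\cE$ by $\cE_k=\cE\otimes\mathrm{Mat}_k(\C)$. The map
\[(\cE_k^0)^\times\times\End^{-1}(e_0^{\oplus k})\to\cE_k^{-1},\qquad(u,f_0)\mapsto(\zeta-f_0)u,\]
has bijective differential at $(1,0)$, so it is dominant. The kernel of $(\zeta-f_0)u$ on $(A^0)^{\oplus k}$ is $\Hom_\Pi(y,x)$, where $y=(V_0^{\oplus k},e_0^{\oplus k},f_0)\in C(k\fn)$. Hence $\dim\Hom_\Pi(y,x)=kc\le k\,h(\fm,\fn)$ for some $y\in C(k\fn)$.
\end{proof}

\subsection{Optimal flags}
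Let $\theta\colon\ZZ^B\to\mathbb Q$ be linear. We evaluate it on a flag through the type, and on $S\in\cA$ through the vector $[S]=(\dim S_{i,l}-\dim S_{i,l-1})_{(i,l)}$. Thus $\theta(\cF/\cF')=\theta(F)-\theta(F')$ for $F'\subseteq F$. A flag of $x$ is \emph{optimal} if it maximizes $\theta$. Since
\[\theta(F+F')+\theta(F\cap F')=\theta(F)+\theta(F'),\]
there is a smallest optimal flag $F^-$ and a largest one $F^+$. If $F$ is optimal, then $\theta\ge0$ on the quotients of $\cF$ in $\cA$. Moreover $\theta<0$ on the non-zero submodules of $\cV/\cF^+$ in $\cA$. Call $S\in\cA$ \emph{semistable} if $\theta(S)=0$ and $\theta\le0$ on its submodules. Lemma~\ref{L:dual} gives
\begin{equation}\label{E:van}
H^2(F^+,S)=0\quad\text{if $S$ is semistable or $S=\cF^\pm$.}
\end{equation}
For $x\in C^\circ$ the types of $F^\pm$ depend only on $\Typ(C)$. We denote them by $\alpha_\theta^\pm(C)$.

\begin{lemma}\label{L:mukai}
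Let $C,C'\in\co(\did)$. If $\alpha^+_\theta(C)=\alpha^+_\theta(C')$, then $\alpha^-_\theta(C)=\alpha^-_\theta(C')$.
\end{lemma}
\begin{proof}
Write $\alpha^\pm=\alpha_\theta^\pm(C)$. It suffices to prove that $\alpha^-\in\Typ(C')$. Indeed, a flag of this type in a point of $C'^\circ$ is optimal, so it contains one of type $\alpha^-_\theta(C')$, and the roles of $C$ and $C'$ can be exchanged.

Fix a filtration $F$ of $V$ of type $\alpha^+$, and let $X$ be the scheme of module structures for which $F$ is a flag. The open subsets $X\cap C^\circ$ and $X\cap C'^\circ$ are non-empty, and $F=F^+$ at each of their points. The differential of the equation $[e,f]=0$ is the map $d^1$ of $K^\bullet(F,\cF)$. By \eqref{E:van}, $X^\circ=X\cap C^\circ$ is therefore smooth, with tangent spaces $Z^1(F,\cF)$.

Consider pairs $(S,\varphi)$ such that $S\in\cA$ is semistable with $[S]=\alpha^+-\alpha^-$, and the image of $\varphi\in K^0(F,S)$ lies in no proper submodule $S'$ with $\theta(S')=0$. A pair is a module over a one-point extension of the algebra of $\cA$, of dimension one at the new vertex. Give a submodule of dimension $\delta\in\{0,1\}$ at the new vertex, with underlying module $S'\subseteq S$, the weight
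\[N\theta(S')-\dim S'+\delta\dim S,\qquad N\gg0.\]
Our conditions say exactly that all proper non-zero submodules have negative weight, and the weight of such a submodule is never zero. By \cite[Propositions 4.3 and 5.3]{King}, the pairs have a projective fine moduli space $\cN$. It does not depend on a point of $X$, and neither do the bundles $K^j=K^j(F,S)$ on it.

Let $x$ lie in $X^\circ$ or in $X\cap C'^\circ$. By \eqref{E:van}, the spaces $Z^1(F,S)$ form a vector bundle $\cG_x$ on $\cN$. Its class $K^1-K^2$ is independent of $x$. It has the section $\sigma_x=d^0\varphi$, which vanishes exactly where $\varphi$ is $R$-linear. In that case $\theta(\im\varphi)\ge0$, so $\varphi$ is surjective. Conversely, a flag of type $\alpha^-$ is optimal, hence contained in $F$ with semistable quotient. The zeros of $\sigma_x$ are therefore in bijection with $\Fl_{\alpha^-}(x)$.

For $x\in X^\circ$ there is exactly one zero $\nu$, given by $F^-$. So the zero scheme $\mathcal I\subseteq X^\circ\times\cN$ of $\sigma$ maps properly and bijectively to $X^\circ$. The derivative of $\sigma$ at $(x,\nu)$ in the direction of $X^\circ$ is, up to sign, the natural map
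\[Z^1(F,\cF)\to Z^1(F,\cF/\cF^-).\]
It is surjective because $H^2(F,\cF^-)=0$. Hence $\mathcal I\to\cN$ is smooth at $(x,\nu)$, of relative dimension $\dim_xX^\circ-\rk\cG_x$. Since $\dim_{(x,\nu)}\mathcal I=\dim_xX^\circ$, we get $\dim_\nu\cN=\rk\cG_x$.

Let $\cZ$ be an irreducible component of $\cN$ through $\nu$ of this dimension. The section $\sigma_x$ has exactly one zero on $\cZ$, so $\int_\cZ c_{\rm top}(\cG_x)>0$ by \cite[Proposition 14.1]{Ful}. For $x'\in X\cap C'^\circ$ the bundle $\cG_{x'}$ has the same rank and Chern classes. Thus $\sigma_{x'}$ has a zero, and $\Fl_{\alpha^-}(x')\neq\emptyset$.
\end{proof}

\begin{prop}\label{P:inj}
For every $\theta$, the map $C\mapsto\alpha_\theta^+(C)$ is injective on $\co(\did)$.
\end{prop}
\begin{proof}
Let $\omega$ be the linear form with $\omega(F)=\sum_{l<n}\dim F_l$. There are rational numbers $0=s_0<\dots<s_q$ such that the order induced by $\theta-s\omega$ on the finite set $\{\alpha\in\NN^B:\lvert\alpha\rvert=\did\}$ is locally constant for $s>0$ different from the $s_j$. Put $\theta_j=\theta-s_j\omega$. For $s_j<s<s_{j+1}$ the optimal flag is unique, and it is both the smallest optimal flag for $\theta_j$ and the largest one for $\theta_{j+1}$. Thus $\alpha^-_{\theta_j}=\alpha^+_{\theta_{j+1}}$. In the same way, $\alpha^-_{\theta_q}$ is the type of the smallest of all flags. By Lemma~\ref{L:mukai}, $\alpha^+_\theta(C)$ determines this type, and hence $C$.
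\end{proof}

\section{Representation theory}
From now on $\fm$ and $\fn$ are fixed, and $n$ is also at least the sum of the lengths of all their segments. Multiples of $\fm$ and $\fn$ will occur only on the geometric side.

\subsection{Quiver Hecke algebras}
Let $\cH(\did)$ be the quiver Hecke algebra of type $A_\infty$ over $\C$, with $Q_{i,i+1}(u,v)=\pm(u-v)$, see \cite{KL}, \cite{Rou}. It is generated by idempotents $1_\bi$, indexed by the words $\bi$ of weight $\did$, by dots $\xi_r$, and by crossings $\tau_r$. Modules are finite-dimensional with nilpotent dots, unless we extend scalars. The convolution $M\circ M'$ is induced from $M\boxtimes M'$, and it is coinduced from $M'\boxtimes M$ \cite[Theorem 2.2]{LV}. The unique simple module $L(i^a)$ of weight $a\cdot i$ has dimension $a!$, and symmetric polynomials in the dots act on it through their constant term.

\begin{thm}\label{T:dict}
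There is an exact monoidal equivalence $\pi\mapsto\pi^\flat$ from the finite length representations with cuspidal support in $\{\rho\nu_\rho^i:i\in\ZZ\}$ to the modules over the algebras $\cH(\did)$. It sends $\rho\nu_\rho^i$ to $L(i)$. It carries the twist by $\nu_\rho^s$, with coefficients in $\C[s]/(s^N)$, to the substitution $\xi_r\mapsto\xi_r+cs$, for a constant $c\ne0$.
\end{thm}

This is the composite of three known equivalences. The first leads to affine Hecke algebras \cite{BuKu}, \cite{SS}, \cite{Hei}, \cite{Roc}, where an unramified twist multiplies all Bernstein generators by one scalar. The second leads to graded Hecke algebras \cite{Lus89}, and the third to $\cH(\did)$ \cite{BrKl}, \cite[§3.2]{Rou}. The formulas for the last two involve only ratios, respectively differences, of the polynomial generators, so they commute with twists. In particular, Conjecture~\ref{C:rigid} does not depend on $\mathbf D$ or $\rho$.

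Let $\Res_i^aM$ be the sum of the spaces $1_\bi M$ for which $\bi$ begins with $i^a$. It is a module over $\cH(a\cdot i)\otimes\cH(\did-a\cdot i)$. We call $M$ \emph{$i$-reduced} if $\Res_i^1M=0$. We use two standard facts, see \cite[Proposition 2.18 and §3.2]{KL}.
\begin{enumerate}
\item[(R1)] $\Res_i^k(M\circ M')$ has a filtration with subquotients $\Res_i^aM\circ\Res_i^{k-a}M'$, where $a$ decreases from the bottom to the top.
\item[(R2)] Let $N$ be simple and $a$ maximal with $\Res^a_iN\neq0$. Then $\Res_i^aN=L(i^a)\boxtimes N'$ with $N'$ simple, and $(a,N')$ determines $N$.
\end{enumerate}

\subsection{Types of modules}
For $\alpha\in\NN^B$ let $\bi(\alpha)$ be the concatenation of the words $i_b^{\alpha_b}$ in the order of $B$. Put $M_\alpha=1_{\bi(\alpha)}M$, a module over $\cH_\alpha=\bigotimes_b\cH(\alpha_b\cdot i_b)$. We call $\alpha$ a \emph{type} of $M$ if $M_\alpha\ne0$, and the lexicographically largest type the \emph{leading type}. One finds it by applying $\Res^a_{i_b}$ with maximal $a$ for each block in turn. This process uses up all letters, by the choice of $n$. By (R2), a simple module $N$ is determined by its leading type $\gamma$, and $N_\gamma=\boxtimes_bL(i_b^{\gamma_b})$.

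Let $w_{\alpha,\beta}$ be the shuffle which interleaves $\bi(\alpha)$ and $\bi(\beta)$ block by block, placing the letters of $\bi(\alpha)$ first in each block. Iterating (R1) gives the \emph{Mackey filtration} of $(M\circ M')_\kappa$. Its steps are indexed by the pairs $(\alpha,\beta)$ with $\alpha+\beta=\kappa$, and $\alpha$ decreases lexicographically from the bottom to the top. The step $(\alpha,\beta)$ is
\[\cH_\kappa\otimes_{\cH_\alpha\otimes\cH_\beta}(M_\alpha\otimes M'_\beta),\]
generated by $\tau_{w_{\alpha,\beta}}(M_\alpha\otimes M'_\beta)$. For $w<w_{\alpha,\beta}$ in the Bruhat order, $1_{\bi(\kappa)}\tau_w(M\otimes M')$ lies in the lower steps.

\begin{lemma}\label{L:lead}
The leading type of $\Z(\fm)^\flat$ is $\gamma(\fm)$.
\end{lemma}
\begin{proof}
The module $\Z([a,b])^\flat\subseteq L(a)\circ\dots\circ L(b)$ is one-dimensional with word $(b,\ldots,a)$, so its leading type is $\gamma([a,b])$. Leading types add under convolution. Hence the product of the $\Z(\Delta)^\flat$, $\Delta\in\fm$, has a composition factor of leading type $\gamma(\fm)$. Its factors other than $\Z(\fm)^\flat$ are of the form $\Z(\fm')^\flat$ with $\fm'<\fm$ in Zelevinsky's order. By induction these have leading types $\gamma(\fm')\neq\gamma(\fm)$.
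\end{proof}

\begin{prop}\label{P:poly}
The set $\Typ(C(\fm))$ lies in the convex hull of the types of $L=\Z(\fm)^\flat$.
\end{prop}
\begin{proof}
Let $U^+$ be the positive half of the enveloping algebra of type $A_\infty$, and let $E^{(\alpha)}$ be the ordered product of the divided powers $E_{i_b}^{(\alpha_b)}$. Let $\did$ be the dimension vector of $\fm$. Consider the space of functions $\alpha\mapsto\lambda(E^{(\alpha)})$, with $\lambda$ a linear form on $U^+_\did$. Its dimension is at most $\dim U^+_\did=\#\co(\did)$. It contains
\[\mathrm{ch}_L(\alpha)=\dim L_\alpha\Big/\prod_b\alpha_b!\]
by \cite[Theorem 1.1]{KL}. Inserting the subspaces $F_{l-1}+(F_l)_{\le i}$ identifies $\Fl_\alpha(x)$ with the variety of chains of submodules of $x$ whose $b$-th quotient has dimension $\alpha_b$ and degree $i_b$. So, by \cite[Theorem 12.13]{Lus91}, the space also contains the Euler characteristics
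\[\delta_C(\alpha)=\chi(\Fl_\alpha(x_C)),\]
where we pick $x_C\in C^\circ$ for each $C\in\co(\did)$.

Let $\theta$ be rational and injective on $\{\alpha\in\NN^B:\lvert\alpha\rvert=\did\}$. Then optimal flags are unique. Hence $\alpha_\theta^+(C)$ is the $\theta$-largest point of the support of $\delta_C$, and $\delta_C$ takes the value $1$ there. These points are distinct by Proposition~\ref{P:inj}. It follows that the $\delta_C$ form a basis, say $\mathrm{ch}_L=\sum_Ca_C\delta_C$. It also follows that the $\theta$-largest type of $L$ is the $\theta$-largest of the $\alpha_\theta^+(C)$ with $a_C\ne0$.

If $\theta$ induces the lexicographic order, then $\alpha_\theta^+(C(\fm'))=\gamma(\fm')$ for all $\fm'$. So $a_{C(\fm)}\neq0$ by Lemma~\ref{L:lead}. Therefore, for all $\theta$ as above, the maximum of $\theta$ on the types of $L$ is at least its maximum on $\Typ(C(\fm))$. Such $\theta$ are dense, which proves the claim.
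\end{proof}

\section{Intertwining operators}
Throughout this section we write $L=\Z(\fm)^\flat$, $N=\Z(\fn)^\flat$, $\gamma=\gamma(\fn)$ and $\Lambda=\Lambda(\Z(\fm),\Z(\fn))$.

\subsection{Algebraic intertwiners}
We recall the intertwiners of \cite[§1.3]{KKK}. One sets $\varphi_r1_\bi=(\tau_r(\xi_r-\xi_{r+1})+1)1_\bi$ if $i_r=i_{r+1}$, and $\varphi_r1_\bi=\tau_r1_\bi$ otherwise. The $\varphi_r$ satisfy the braid relations and permute the dots, and $\varphi_r^21_\bi=1_\bi$ if $i_r=i_{r+1}$. Where $\xi_r-\xi_{r+1}$ is invertible, put $\phi_r1_\bi=\varphi_r(\xi_r-\xi_{r+1})^{-\delta_{i_r,i_{r+1}}}1_\bi$. Then $\phi_r-\tau_r$ is a rational function of the dots, and
\begin{equation}\label{E:square}
\phi_r^21_\bi=\pm(\xi_r-\xi_{r+1})^{-(i_r,i_{r+1})}1_\bi.
\end{equation}
For a module $M$ let $M_z=M[[z]]$, with $\xi_r$ acting as $\xi_r+z$. If $w$ is the permutation exchanging the two factors, then $v\otimes u\mapsto\phi_w(u\otimes v)$ defines a homomorphism
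\[J_{M,M'}\colon(M'\circ M_z)[z^{-1}]\to(M_z\circ M')[z^{-1}].\]
It is natural in $M$ and $M'$. For convolution products it is the composite of the operators of the factors. By the \emph{pole order} of a map between $\C[[z]]$-lattices, defined after inverting $z$, we mean the least $a\in\ZZ$ such that $z^a$ times the map respects the lattices.

\begin{lemma}\label{L:transfer}
The pole order of $J_{L,N}$ is $\Lambda$.
\end{lemma}
\begin{proof}
After a common twist, the parameter $s$ of $M_{\pi,\sigma}(s)$ appears only on $\pi$. We expand in $s$, transport the operator by Theorem~\ref{T:dict}, and claim that we obtain $J_{\pi^\flat,\sigma^\flat}$ up to a unit of $\C[[z]]$.

Let first $\pi=\rho\nu_\rho^i$ and $\sigma=\rho\nu_\rho^j$. By Frobenius reciprocity the space of homomorphisms is one-dimensional over $\C((z))$. Both operators have pole order $\delta_{i,j}$, see \cite[§4]{Dro25} for the analytic one. This proves the claim in this case. In general, embed $\pi$ and $\sigma$ into products of cuspidal representations. Both operators are then restrictions of the same composite of rank one operators.
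\end{proof}

\subsection{Extreme matrix coefficients}
Since $\gamma$ is the leading type of $N$, the step $(\gamma,\beta)$ of the Mackey filtration of $(N\circ L)_{\gamma+\beta}$ is a submodule $S_\beta$. Likewise, the step $(\beta,\gamma)$ of $(L\circ N)_{\gamma+\beta}$ is a quotient $S_\beta'$. So every homomorphism $N\circ L\to L\circ N$ induces a map $S_\beta\to S'_\beta$, which we call its \emph{$\beta$-coefficient}. The same applies with $L_z$ in place of $L$, compatibly with reduction modulo $z$.

\begin{lemma}\label{L:nonzero}
A non-zero homomorphism $N\circ L\to L\circ N$ has a non-zero $\beta$-coefficient for some $\beta$.
\end{lemma}
\begin{proof}
We treat one block at a time. Let $N$ be any simple module, let $L_1,L_2$ be any modules, and let $\psi\colon N\circ L_1\to L_2\circ N$ be non-zero. Fix $i$. Let $g$ and $k$ be maximal with $\Res_i^gN\ne0$ and $X=\Res_i^k(\im\psi)\ne0$. We regard all restrictions as modules over the second tensor factor. Then $X$ is $i$-reduced.

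For $a<g$, the module $\Res_i^aN$ has no non-zero $i$-reduced submodule or quotient. Otherwise, by adjunction, $N$ would be a quotient of $L(i^a)\circ X'$ or a submodule of $X'\circ L(i^a)$, with $X'$ $i$-reduced. By (R1) this forces $g\le a$. By adjunction again, for every $L'$ and every $i$-reduced $X'$,
\[\Hom(\Res_i^aN\circ L',X')=0=\Hom(X',L'\circ\Res_i^aN).\]
Now apply (R1). It follows that $k\ge g$, that the bottom step $\Res_i^gN\circ\Res_i^{k-g}L_1$ maps onto $X$, and that $X$ injects into the top step $\Res_i^{k-g}L_2\circ\Res_i^gN$. The induced map between these steps is thus non-zero, with image $X$. It has the form $N'\circ L_1'\to L_2'\circ N'$, with $N'$ the simple module of (R2).

We repeat this for all blocks. The integers $g$ are the entries of $\gamma$, and the integers $k$ are those of the leading type $\kappa$ of the image of the given homomorphism. The last map is the $(\kappa-\gamma)$-coefficient.
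\end{proof}

For a type $\beta$, let $b(r)$ be the block of the $r$-th letter of $\bi(\beta)$. Let $c_{j,\beta}$ be the homogeneous part of degree $j$ of the power series
\[\prod_r(1+\xi_r)^{-\langle\gamma,\epsilon_{b(r)}\rangle}\,1_{\bi(\beta)}.\]

\begin{prop}\label{P:corner}
For a type $\beta$ of $L$, the $\beta$-coefficient of $J_{L,N}$ has pole order
\[\Lambda_\beta=\langle\gamma,\beta\rangle+\max\{j\ge 0:c_{j,\beta}L\ne0\}.\]
Moreover, $\Lambda=\max_\beta\Lambda_\beta$.
\end{prop}
\begin{proof}
Put $w_1=w_{\gamma,\beta}$ and $w_2=w_{\beta,\gamma}$, and let $w_3$ exchange the two parts of each block. Then $w=w_1^{-1}w_3w_2$, and the lengths add up. Let $v\in N_\gamma$ and $u\in L_\beta$. The difference $\phi_{w_a}-\tau_{w_a}$ involves only $\tau_{w'}$ with $w'<w_a$. Hence $\phi_{w_1}(v\otimes u)=\tau_{w_1}(v\otimes u)$, and $\phi_{w_2}(u\otimes v)$ maps to $1\otimes(u\otimes v)$ in the top step. We obtain
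\[J_{L,N}(\tau_{w_1}(v\otimes u))=\phi_{w_1}\phi_{w_1^{-1}}\phi_{w_3}\phi_{w_2}(u\otimes v).\]
Consider a letter of $u$ in block $b'$, with dot $z+\xi$, and a letter of $v$ in block $b$, with dot $\xi'$. If $b'<b$, the pair is crossed by $w_1$ and contributes $\pm(z+\xi-\xi')^{-(i_b,i_{b'})}$, by \eqref{E:square}. If $b'=b$, it contributes $\pm(z+\xi-\xi')^{-1}$ when we replace $\phi_{w_3}$ by $\varphi_{w_3}$. The product of all these factors is symmetric in the $\xi'$ of each block. As $N_\gamma=\boxtimes_bL(i_b^{\gamma_b})$, we may put $\xi'=0$. So the $\beta$-coefficient is given by
\[\tau_{w_1}(v\otimes u)\mapsto\pm\varphi_{w_3}\otimes(Tu\otimes v),\qquad T=\prod_r(z+\xi_r)^{-\langle\gamma,\epsilon_{b(r)}\rangle}=\sum_{j\ge0}c_{j,\beta}\,z^{-\langle\gamma,\beta\rangle-j}.\]
The vectors on the left generate the bottom step, and $\varphi_{w_3}$ is a unit of $\cH_{\gamma+\beta}$. This proves the first claim. The second follows from Lemma~\ref{L:transfer} and from Lemma~\ref{L:nonzero}, applied to $z^\Lambda J_{L,N}$ modulo $z$.
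\end{proof}

\subsection{A congruence}
Let $p$ be a prime, unrelated to $\mathbf F$, and let $W=\C^p$ be a $p$-dimensional irreducible representation of the Heisenberg group of order $p^3$. The group $\Gamma=(\ZZ/p)^2$ acts projectively on $W$, and $\End(W)$ is its regular representation $\C[\Gamma]$.

\begin{lemma}\label{L:smith}
Let $\Gamma$ act on a smooth projective variety $\cZ$, with connected fixed locus $\cZ_0$ and $T\cZ|_{\cZ_0}=T\cZ_0\otimes\C[\Gamma]$ in equivariant $K$-theory. Let $\cW_a$ be finitely many virtual $\Gamma$-bundles with $\cW_a|_{\cZ_0}=\cW_a^0\otimes\C[\Gamma]$. If $\sum_aj_a=\dim\cZ_0$, then
\[\int_\cZ\prod_ac_{p^2j_a}(\cW_a)\equiv\int_{\cZ_0}\prod_ac_{j_a}(\cW_a^0)\pmod p.\]
\end{lemma}
\begin{proof}
We use $\Gamma$-equivariant cohomology with coefficients in $\mathbb F_p$. The polynomial
\[D(u)=\prod_{\lambda\in\widehat\Gamma}(u+c_1(\lambda))=u^{p^2}+\dots+Qu\]
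is additive, and $Q$ is not a zero divisor in $H^*(B\Gamma)$. Let $\cW$ be one of the $\cW_a$ and let $d=\rk\cW^0$. Expand the series $\sum_kc_k^\Gamma(\cW)u^{p^2d-k}$ in terms of the $u^{k'}D(u)^{k''}$ with $0\le k'<p^2$ and $k''\in\ZZ$. Let $\tilde c_j$ be the coefficient of $D(u)^{d-j}$. It is an equivariant lift of $c_{p^2j}(\cW)$.

On $\cZ_0$ the series equals $\prod_\eta(D(u)+D(\eta))^{\pm1}$, where $\eta$ runs through the Chern roots of the positive and the negative part of $\cW^0$. Hence $\tilde c_j$ restricts to $Q^jc_j(\cW^0)$ plus terms of higher degree on $\cZ_0$. Similarly, the Euler class of the normal bundle is $Q^{\dim\cZ_0}$ plus terms of positive degree on $\cZ_0$. After inverting $Q$, the localization theorem \cite[Chapter 3]{AP} expresses $\int_\cZ$ as the integral over $\cZ_0$ of the restriction divided by this Euler class. Apply it to the product of the $\tilde c_{j_a}$. Only the leading terms contribute, and the powers of $Q$ cancel.
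\end{proof}

We next recall the geometric realization of $\cH(\did)$. Let $\mathbf s=((i_1,a_1),\ldots,(i_q,a_q))$ have weight $\did$. Let $\cB_{\mathbf s}$ be the variety of chains of graded subspaces of $V$ whose $r$-th quotient $\cU_r$ has dimension $a_r$ and degree $i_r$. It is a product of partial flag varieties of the $V_i$. Let $Y_{\mathbf s}\subseteq E^+(\did)\times\cB_{\mathbf s}$ be the vector bundle of pairs in which $e$ preserves the chain, and let $P_{\mathbf s}$ be the derived direct image on $E^+(\did)$ of its constant sheaf $\C$. Words and types are special sequences $\mathbf s$. For a type $\alpha$, the variety $Y_\alpha$ consists of the pairs $(e,F)$ with $F$ of type $\alpha$ and $eF_l\subseteq F_{l-1}$. We use three kinds of morphisms between shifts of the $P_{\mathbf s}$.
\begin{enumerate}
\item[(a)] Merging adjacent steps of the same degree gives a smooth proper map $Y_{\mathbf s}\to Y_{\mathbf s'}$, which is a base change of $\cB_{\mathbf s}\to\cB_{\mathbf s'}$. We take its pull-back or its push-forward.
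\item[(b)] Exchanging adjacent steps of different degrees does not change $\cB_{\mathbf s}$. The two varieties $Y$ are equal, or one is a subbundle of the other whose quotient is the $\mathcal Hom$-bundle between the two steps. We take the restriction or the push-forward.
\item[(c)] We take the cup product with $c_j(\cW)$, where $\cW$ is an integral combination of the $\cU_r$.
\end{enumerate}
By \cite[Theorem 3.6]{VV}, $\cH(\did)$ is the equivariant Ext-algebra of $\bigoplus_\bi P_\bi$. Up to signs, $\xi_r$ is $c_1(\cU_r)$, and $\tau_r$ is either a morphism (b) or a push-forward followed by a pull-back as in (a).

\begin{prop}\label{P:upper}
For all sufficiently large primes $p$ we have $p^2\Lambda\le\hp(C(p\fn),C(p\fm))$.
\end{prop}
\begin{proof}
By Proposition~\ref{P:corner}, $\Lambda=\langle\gamma,\beta\rangle+j$ for some $\beta,j$ with $c_{j,\beta}L\ne0$. Up to sign, $c_{j,\beta}$ is the cup product with $c_j(-\cK)$ on $P_{\bi(\beta)}$, where $\cK=\sum_b\langle\gamma,\epsilon_b\rangle\cU_b$ is pulled back from $Y_\beta$. Put $\alpha=\gamma(\fm)$.

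\emph{Step 1: a non-zero Chern number.} The orbit $O_\fm$ is open in the image of $Y_\alpha$, and the fibres over it are points. So $P_\alpha$ is the constant sheaf of $O_\fm$ in a neighbourhood of $O_\fm$. The cohomology $M$ of the stalk of $\bigoplus_\bi P_\bi$ at a point of $O_\fm$ is an $\cH(\did)$-module of leading type $\alpha$, and $\dim M_\alpha=\prod_b\alpha_b!$. By Lemma~\ref{L:lead} and (R2), $L$ is a subquotient of $M$ with $L_\alpha=M_\alpha$.

As $L$ is simple and $c_{j,\beta}L\neq0$, the elements $1_{\bi(\alpha)}u\,c_{j,\beta}\,u'1_{\bi(\alpha)}$, with $u,u'$ monomials in the generators, span $\End(M_\alpha)$. Compose them with the pull-back and the push-forward along $Y_{\bi(\alpha)}\to Y_\alpha$. We find an endomorphism $A$ of $P_\alpha$ which is a composite of morphisms (a)--(c), has $c_j(-\cK)$ among its factors, and is non-zero on $O_\fm$. It necessarily has degree zero, and it acts on $O_\fm$ by the scalar $A(1)\in H^0(Y_\alpha)$.

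On the spaces $H^*(Y_{\mathbf s})=H^*(\cB_{\mathbf s})$, each factor of $A$ is a pull-back or push-forward along a projection of flag varieties, or the product with a Chern class. Let $\cB_0,\ldots,\cB_q$ be the flag varieties met along the way. Let $\cZ_0\subseteq\cB_0\times\dots\times\cB_q$ consist of the tuples whose last entry is a fixed point $F$ of $\cB_q$, and whose consecutive entries are related by the given projections in case (a) and equal otherwise. It is an iterated bundle of flag varieties. By base change,
\[0\neq A(1)=\int_{\cZ_0}\prod_ac_{j_a}(\cW^0_a)\in\ZZ,\]
where the product runs over the Chern classes coming from (b) and (c).

\emph{Step 2: multiplication by $p$.} Let $p$ be a prime not dividing $A(1)$. Replace $V$ by $V\otimes W$, multiply the dimensions of all steps by $p$, and in (c) replace each $c_{j'}(\cW)$ by $c_{p^2j'}(W^*\otimes\cW)$. All degrees are multiplied by $p^2$. We obtain an endomorphism $A_p$ of $P_{p\alpha}$ of degree zero. As before, $A_p(1)$ is a Chern number of a variety $\cZ$, for which we choose the last entry $F\otimes W$.

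The group $\Gamma$ acts on $\cZ$. A subspace of $V\otimes W$ is $\Gamma$-fixed exactly if it has the form $V'\otimes W$, so $\cZ^\Gamma=\cZ_0$. The bundles $W^*\otimes\cU_r$ and $\mathcal Hom(\cU_r,\cU_{r'})$ are $\Gamma$-equivariant. On $\cZ_0$ they become the original bundles $\cU_r$ and $\mathcal Hom(\cU_r,\cU_{r'})$ tensored with $\C[\Gamma]$. The tangent bundle of $\cZ$ is an iterated extension of bundles of the second kind. Lemma~\ref{L:smith} gives $A_p(1)\equiv A(1)\pmod p$. Hence $A_p$ is a non-zero scalar near $O_{p\fm}$.

\emph{Step 3: vanishing cycles.} Choose $x=(V\otimes W,e,f)\in C(p\fm)^\circ$ and $y\in C(p\fn)^\circ$ with $\dim\Hom_\Pi(y,x)$ minimal. Under the trace pairing, $f$ is a conormal vector to $O_{p\fm}$ at $e$. Choose a polynomial $\psi$ on $E^+(p\did)$ with $\psi(e)=0$ and $d\psi_e=f$, whose restriction to $O_{p\fm}$ has a non-degenerate critical point at $e$. Let $\Phi$ denote the stalk at $e$ of the vanishing cycle functor of $\psi$. Then $\Phi(P_{p\alpha})$ is one-dimensional and $\Phi(A_p)\ne0$. So $\Phi$ does not kill any factor of $A_p$. One of these factors is the cup product with
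\[c=c_{p^2j}(-\cK_p),\qquad\cK_p=\sum_b\langle p\gamma,\epsilon_b\rangle\,\cU_b,\]
on a variety $Y$ which is smooth and proper over $Y_{p\beta}$.

By proper base change, the value of $\Phi$ on the direct image of $\C_Y$ is the cohomology of the fibre of $Y$ over $e$, with coefficients in the vanishing cycles of the pull-back of $\psi$. These are supported on the critical locus. A point $(e,F')$ of $Y_{p\beta}$ is critical only if $f$ is orthogonal to all $e'$ with $e'F'_l\subseteq F'_{l-1}$ for every $l$. This means that $f$ preserves $F'$, that is, $F'\in\Fl_{p\beta}(x)$.

If $c$ vanished on the compact set $\Fl_{p\beta}(x)$, it would vanish on a neighbourhood of it in $Y_{p\beta}$, and $\Phi$ would kill the cup product with $c$. Thus $c\ne0$ on $\Fl_{p\beta}(x)$. The kernel flag of $y$ has type $p\gamma$, so Lemma~\ref{L:chern} yields
\[\dim\Hom_\Pi(y,x)\ge\langle p\gamma,p\beta\rangle+p^2j=p^2\Lambda.\qedhere\]
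\end{proof}

\subsection{Computation of poles}
Since $x^{\oplus k}\in C(k\fm)$ for $x\in C(\fm)$, we have for all multisegments
\begin{equation}\label{E:sub}
\hp(C(k'\fn),C(k\fm))\le kk'\,\hp(C(\fn),C(\fm)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:corner} and~\ref{P:poly},
\[\Lambda\ge\max_{L_\beta\neq0}\langle\gamma,\beta\rangle\ge h(\fm,\fn).\]
For a large prime $p$, Proposition~\ref{P:upper}, \eqref{E:sub} and Proposition~\ref{P:stable} give
\[p^2\Lambda\le\hp(C(p\fn),C(p\fm))\le p\,\hp(C(p\fn),C(\fm))=p^2h(\fm,\fn).\]
Hence $\Lambda=h(\fm,\fn)$, and the first equality is Proposition~\ref{P:stable}.

For the second, let $[a,b]^\vee=[-b,-a]$. We have $\Lambda(\pi,\sigma)=\Lambda(\sigma^\vee,\pi^\vee)$ and $\hp(C(\fn),C(\fm))=\hp(C(\fm^\vee),C(\fn^\vee))$, see \cite[§4]{Dro25}. It suffices therefore to apply the first equality to $(\fn^\vee,\fm^\vee)$ and $\rho^\vee$. The formula for $\fd$ now follows from \eqref{E:CB}.
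\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The two formulas for $\Lambda$ show that it is homogeneous in each variable, which is (1). Together with \eqref{E:sub} they also give $\Lambda\le\hp$ for every pair. If $k'\ge rr'$, then
\[kk'\Lambda=\Lambda(\Z(k\fm),\Z(k'\fn))\le\hp(C(k'\fn),C(k\fm))\le k\,\hp(C(k'\fn),C(\fm))=kk'\Lambda.\]
The case $k\ge rr'$ is symmetric. This proves the formula for $\Lambda$ in (2).

If $\ex(C(\fn),C(\fn))=0$, then the closure of the set of direct sums of $k$ points of $C(\fn)$ is an irreducible component, by \cite[Theorem 1.2]{CBS}. It lies in $C(k\fn)$, so it equals $C(k\fn)$. Hence $\hp(C(k\fn),C(\fm))=k\,\hp(C(\fn),C(\fm))$. The case of $C(\fm)$ is symmetric. This proves the formula for $\Lambda$ in (3).

The hypotheses of (2) and (3) are symmetric in the two multisegments, so \eqref{E:CB} gives the formulas for $\fd$.
\end{proof}

\subsection{\texorpdfstring{$\square$}{Square}-irreducible representations}
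\begin{proof}[Proof of Theorem~\ref{T:rigid}]
Take $\fn=\fm$, so that $N=L$. Since $L\circ L$ is simple, $z^\Lambda J_{L,L}$ is a scalar modulo $z$. For a type $\beta\ne\gamma$ of $L$, the bottom step $(\gamma,\beta)$ and the top step $(\beta,\gamma)$ are different, so the $\beta$-coefficient of a scalar vanishes. By Proposition~\ref{P:corner} we get $\langle\gamma,\beta\rangle\le\Lambda_\beta<\Lambda$ for these $\beta$. It follows that $\Lambda=\Lambda_\gamma=\langle\gamma,\gamma\rangle$, since the $c_{j,\gamma}$ with $j>0$ are symmetric in each block and so kill $L_\gamma$. By Proposition~\ref{P:poly},
\begin{equation}\label{E:strict}
\langle\gamma,\beta\rangle<\langle\gamma,\gamma\rangle\quad\text{for all }\beta\in\Typ(C(\fm))\setminus\{\gamma\}.
\end{equation}
By Theorem~\ref{T:main}, for large $k$ there are $x=(V,e,f)\in C(\fm)^\circ$ and $y\in C(k\fm)^\circ$ with
\[\dim\Hom_\Pi(x,y)=k\langle\gamma,\gamma\rangle.\]

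Suppose that $C(\fm)$ is not rigid. Then the stabilizer of $e$ has no open orbit on the conormal space $\End^{-1}(e)$, so $[f,\End^0(e)]\ne\End^{-1}(e)$. Choose $u\in E^+(\did)$ which is orthogonal, for the trace pairing, to the first space but not to the second. Then $[u,f]$ is orthogonal to $\End^0(e)$, so $[u,f]+[e,v]=0$ for some $v$ of degree $-1$. The pair $(u,v)$ defines an extension
\[0\to x\to\tilde x\to x\to0.\]
It does not split over $\C[e]$, because $u$ is not tangent to $O_\fm$. So $\tilde x$ and $x\oplus x$ are not isomorphic as graded $\C[e]$-modules, and the kernel flag of $\tilde x$ does not have type $2\gamma$. This flag induces the kernel flag on the submodule $x$ and some flag on the quotient. Its type is therefore $\gamma+\beta$ with $\beta\in\Typ(C(\fm))\setminus\{\gamma\}$. Lemma~\ref{L:chern} gives
\[\langle\gamma+\beta,k\gamma\rangle\le\dim\Hom_\Pi(\tilde x,y)\le2\dim\Hom_\Pi(x,y)=2k\langle\gamma,\gamma\rangle.\]
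Thus $\langle\beta,\gamma\rangle\le\langle\gamma,\gamma\rangle$. By \eqref{E:sym} we have $\langle\beta,\gamma\rangle+\langle\gamma,\beta\rangle=2\langle\gamma,\gamma\rangle$, so $\langle\gamma,\beta\rangle\ge\langle\gamma,\gamma\rangle$. This contradicts \eqref{E:strict}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AP} C.~Allday and V.~Puppe. \emph{Cohomological methods in transformation groups}. Cambridge Univ. Press, 1993.
\bibitem{BrKl} J.~Brundan and A.~Kleshchev. Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras. \emph{Invent. Math.} 178, 2009.
\bibitem{BuKu} C.~Bushnell and P.~Kutzko. \emph{The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups}. Ann. of Math. Stud. 129, 1993.
\bibitem{CCJ} R.~Canesin, P.~Cao and G.~Janssens. Additive categorification of the monoidal $\Lambda$-invariant. arXiv:2605.03925.
\bibitem{CFM} P.~Cao, R.~Fujita and K.~Murakami. Partial $F$-invariants and cluster categorifications. arXiv:2609.08781.
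\bibitem{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller. Valuative independence and cluster theta reciprocity. Preprint, 2025.
\bibitem{CB} W.~Crawley-Boevey. On homomorphisms from a fixed representation to a general representation of a quiver. \emph{Trans. Amer. Math. Soc.} 348, 1996.
\bibitem{CBS} W.~Crawley-Boevey and J.~Schr\"oer. Irreducible components of varieties of modules. \emph{J. Reine Angew. Math.} 553, 2002.
\bibitem{DM} H.~Derksen and V.~Makam. Polynomial degree bounds for matrix semi-invariants. \emph{Adv. Math.} 310, 2017.
\bibitem{Dro25} J.~Droschl. Poles of intertwining operators in terms of irreducible components of Lusztig's characteristic variety in type $A$. arXiv:2508.13817.
\bibitem{Dro26a} J.~Droschl. Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles. arXiv:2608.29312.
\bibitem{Dro26b} J.~Droschl. Socle formulas and pole orders in type $A$ via vanishing cycles. arXiv:2612.02107.
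\bibitem{Fei} J.~Fei. Tropical $F$-polynomials \& general presentations. \emph{J. Lond. Math. Soc.} 107, 2023.
\bibitem{FoRe} M.~Fortin and C.~Reutenauer. Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank. \emph{S\'em. Lothar. Combin.} 52, 2004.
\bibitem{FR} E.~Frenkel and N.~Reshetikhin. The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras. \emph{Contemp. Math.} 248, 1999.
\bibitem{Ful} W.~Fulton. \emph{Intersection theory}. Second edition, Springer, 1998.
\bibitem{GS} C.~Geiss and J.~Schr\"oer. Extension-orthogonal components of preprojective varieties. \emph{Trans. Amer. Math. Soc.} 357, 2005.
\bibitem{Hei} V.~Heiermann. Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques. \emph{Selecta Math.} 17, 2011.
\bibitem{HZ} D.~Hernandez and H.~Zhang. Shifted Yangians and polynomial $R$-matrices. \emph{Publ. Res. Inst. Math. Sci.} 60, 2024.
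\bibitem{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam. Non-commutative Edmonds' problem and matrix semi-invariants. \emph{Comput. Complexity} 26, 2017.
\bibitem{KLS} D.~Kaledin, M.~Lehn and C.~Sorger. Singular symplectic moduli spaces. \emph{Invent. Math.} 164, 2006.
\bibitem{KKK} S.-J.~Kang, M.~Kashiwara and M.~Kim. Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras. \emph{Invent. Math.} 211, 2018.
\bibitem{KL} M.~Khovanov and A.~Lauda. A diagrammatic approach to categorification of quantum groups I. \emph{Represent. Theory} 13, 2009.
\bibitem{King} A.~King. Moduli of representations of finite-dimensional algebras. \emph{Quart. J. Math.} 45, 1994.
\bibitem{LM16} E.~Lapid and A.~M\'inguez. On parabolic induction on inner forms of the general linear group over a non-archimedean local field. \emph{Selecta Math.} 22, 2016.
\bibitem{LM25} E.~Lapid and A.~M\'inguez. A binary operation on irreducible components of Lusztig's nilpotent varieties II. \emph{Pure Appl. Math. Q.} 21, 2025.
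\bibitem{LM26} E.~Lapid and A.~M\'inguez. Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type $A$. arXiv:2610.26764.
\bibitem{LV} A.~Lauda and M.~Vazirani. Crystals from categorified quantum groups. \emph{Adv. Math.} 228, 2011.
\bibitem{Lus89} G.~Lusztig. Affine Hecke algebras and their graded version. \emph{J. Amer. Math. Soc.} 2, 1989.
\bibitem{Lus91} G.~Lusztig. Quivers, perverse sheaves, and quantized enveloping algebras. \emph{J. Amer. Math. Soc.} 4, 1991.
\bibitem{Qi} Y.~Qi. A categorification of a quantum Frobenius map. \emph{J. Inst. Math. Jussieu} 18, 2019.
\bibitem{Roc} A.~Roche. Parabolic induction and the Bernstein decomposition. \emph{Compositio Math.} 134, 2002.
\bibitem{Rou} R.~Rouquier. 2-Kac--Moody algebras. arXiv:0812.5023.
\bibitem{SS} V.~S\'echerre and S.~Stevens. Smooth representations of $\mathrm{GL}_m(D)$ VI: semisimple types. \emph{Int. Math. Res. Not.}, 2012.
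\bibitem{VV} M.~Varagnolo and E.~Vasserot. Canonical bases and KLR-algebras. \emph{J. Reine Angew. Math.} 659, 2011.
\bibitem{Zel} A.~Zelevinsky. Induced representations of reductive $\mathfrak p$-adic groups II. \emph{Ann. Sci. \'Ecole Norm. Sup.} 13, 1980.
\end{thebibliography}
\end{document}
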